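\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Cost}{Cost}
\DeclareMathOperator{\Pay}{Pay}
\DeclareMathOperator*{\EE}{\mathbb{E}}
\newcommand{\up}[1]{\lceil #1\rceil_u}

\title{Learning Deterministic Truthful Auctions from Arbitrary Algorithms in Single-Parameter Covering Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time black-box reduction from dominant-strategy mechanism design to algorithm design for all single-parameter covering environments with independent bounded costs. Given any algorithm and samples from the unknown cost distributions, the reduction learns a deterministic truthful auction whose expected social cost is at most $e$ times that of the algorithm, plus an additive $\varepsilon$. Given any $\alpha$-approximation algorithm, it learns a deterministic truthful auction whose expected payment is at most $e\alpha$ times that of the best Bayesian mechanism, plus $\varepsilon$. The algorithm need not be monotone, and it need not come with a relaxation or an approximation scheme. Without a prior, we obtain a universally truthful reduction that loses a factor of $O(\log(n\alpha))$ on every input.
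\end{abstract}

\section{Introduction}\label{intro}

Consider an auctioneer who must buy a feasible set of services from $n$ sellers, such as links that connect a network or sets that cover a universe. Buying more never hurts feasibility. The cost $c_i\in[0,H]$ of seller~$i$ is private, and is drawn independently from an unknown distribution $F_i$. The auctioneer has samples from each $F_i$. The underlying optimization problem is typically NP-hard, so she also has an algorithm that solves it only approximately. She would like to turn these into a dominant-strategy truthful auction that is about as good as the algorithm.

For revenue maximization, \citet{GN} show how to learn such an auction efficiently. In computationally hard environments, however, their theorem assumes that the approximation algorithm is already \emph{monotone}, and that it induces few distinct rounded auctions. Monotonicity is equivalent to truthfulness, so the first assumption sets aside a basic question of algorithmic mechanism design: can a good algorithm always be turned into a good truthful auction?

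If Bayesian incentive compatibility suffices, then the answer is positive, both for welfare \citep{HL} and for revenue \citep{CDW}. Dominant strategies are harder. The equivalence of the two notions \citep{GGKMS} does not provide an efficient reduction. Known dominant-strategy reductions use more than black-box access, such as a linear relaxation \citep{LS,MS12} or a fully polynomial approximation scheme \citep{DR}; or they lose a logarithmic factor \citep{BLP}; or they run in time polynomial in the support size of the joint prior \citep{MS13}. On the negative side, \citet{CIL} rule out reductions that preserve worst-case approximation ratios in general single-parameter environments, and \citet{GLT} rule out maximal-in-distributional-range reductions even with a prior. Most recently, \citet{BHL} showed that preserving expected welfare up to a small additive error requires $\exp(n^{\Omega(1)})$ calls to the algorithm. They leave open the question of \citet{GLT}: is a constant-factor loss achievable with polynomially many calls, for arbitrary independent priors?

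\medskip

In this paper we answer the covering (cost-minimization) form of this question positively, with a deterministic auction and the constant $e$. The construction has two steps. We first round each bid to a representative of an interval that contains it. We then buy from each seller whatever the algorithm would have bought from her at \emph{any higher} rounded bid. The second step, which we call taking the \emph{envelope}, makes every algorithm monotone and preserves feasibility. Its cost is the difficulty: the algorithm may choose unrelated sellers at different bids, and the envelope buys from all of them. Fine intervals therefore lead to buying too much, while coarse intervals hide the costs from the algorithm. Our main observation is that the tradeoff between the two is an instance of the \emph{online bidding} problem \citep{CKNY}, in which geometrically growing guesses lose only a constant factor.

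\begin{lemma}[See also Proposition~\ref{pointwise}]\label{intro-pointwise}
For every Bayesian incentive compatible allocation rule in a covering environment and every $\eta>0$, there is a distribution over envelope roundings of that rule under which every type of every seller has interim allocation at most $e$ times her original one, plus $e\eta$. Each of these roundings is deterministic and dominant-strategy truthful, and is evaluated using $O(n\log(2+1/\eta))$ calls to the rule.
\end{lemma}

The representatives in Lemma~\ref{intro-pointwise} are drawn from the prior conditioned on their intervals, so the algorithm sees inputs with exactly the distribution that it was designed for. This is the randomized rounding of \citet{GN}, and is closely related to the resampling of \citet{HL}. Unlike in those papers, the intervals are chosen so that the interim allocation drops by a factor of $e$ from each one to the next. Combining this with ironing on the empirical distribution gives our main theorem.

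\begin{theorem}[See also Theorem~\ref{cost}]\label{intro-cost}
Given black-box access to any algorithm $A$ for a covering environment, and $\poly(H,n,1/\varepsilon,\log 1/\delta)$ samples from each $F_i$, one can learn in polynomial time a deterministic truthful auction whose expected social cost, with probability at least $1-\delta$, is at most $e$ times that of $A$, plus $\varepsilon$.
\end{theorem}

Covering environments include more than procurement. They also capture selling problems in which the objective is the production cost plus the values of the unserved buyers \citep[as in][]{FLSS}, and scheduling problems in which jobs have private delay costs. Some loss is unavoidable: replacing each allocation $x_i$ with $1-x_i$ in the lower bound of \citet{BHL} shows that the factor $e$ in Theorem~\ref{intro-cost} cannot be replaced with $1$.

The procurement counterpart of revenue maximization is payment minimization. Here we use a geometric grid of prices, and choose the representatives so that the objective of the algorithm bounds the payments of the envelope. This yields the covering analogue of the last theorem of \citet{GN}, with both of its assumptions on the algorithm removed.

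\begin{theorem}[See also Theorem~\ref{payment}]\label{intro-payment}
Given any $\alpha$-approximation algorithm for a covering environment, one can learn from polynomially many samples, in polynomial time, a deterministic truthful auction whose expected payment, with high probability, is at most $e\alpha$ times that of the optimal Bayesian mechanism, plus $\varepsilon$.
\end{theorem}

Finally, when there is no prior, random inflation of the bids can take its place.

\begin{theorem}[See also Theorem~\ref{priorfree}]\label{intro-priorfree}
Every $\alpha$-approximation algorithm for a binary covering environment with no indispensable seller yields a polynomial-time universally truthful auction with approximation ratio $O(\alpha\log(n\alpha))$ on every input.
\end{theorem}

Two questions remain open. First, our results do not settle the original form of the question of \citet{GLT}, which asks for a constant fraction of the \emph{welfare} in packing environments. Second, we show that $e$ is optimal among reductions that feed the algorithm independently resampled bids, but we do not know whether it is optimal among all reductions.

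\subsection{Structure}

Section~\ref{model} sets up the model and defines envelope rounding. Section~\ref{existence} proves Lemma~\ref{intro-pointwise}. Theorems~\ref{intro-cost}, \ref{intro-payment} and~\ref{intro-priorfree} are proved in Sections~\ref{empirical}, \ref{payments} and~\ref{noprior}, respectively. Appendix~\ref{examples} contains the example showing that our method cannot beat $e$.

\section{Model, Definitions, and Background}\label{model}

\subsection{Covering Environments}

Fix a set $Q\subseteq[0,1]$ of quantities. An \emph{outcome} is a vector $x=(x_0;x_1,\ldots,x_n)$. Here $x_i\in Q$ is the quantity that seller $i$ supplies, at a cost to her of $c_ix_i$, and $x_0\in[0,nH]$ is an expense that the auctioneer bears herself (zero in pure procurement).

\begin{definition}[Covering Environment]
A set $X$ of outcomes is a \emph{covering environment} if raising any of the coordinates $x_1,\ldots,x_n$ of an outcome in $X$, within $Q$, yields an outcome in $X$. It is \emph{binary} if $Q=\{0,1\}$ and $x_0$ is always zero.
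\end{definition}

For example, in facility location, $x_i$ indicates that facility $i$ is opened and $x_0$ is the connection cost. When selling, $x_i$ indicates that buyer $i$ is \emph{not} served, $c_i$ is her value, and $x_0$ is the production cost. In scheduling, $x_i$ is the normalized completion time of job $i$, which can be raised by withholding the result.

An \emph{algorithm} is a measurable map $A$ from profiles of nonnegative numbers to $X$. It is an \emph{$\alpha$-approximation} if for every such profile $w$,
\[
A_0(w)+\sum_{i\ge1} w_iA_i(w)\;\le\;\alpha\cdot\inf_{x\in X}\Bigl(x_0+\sum_{i\ge1} w_ix_i\Bigr).
\]
For a product distribution $F=F_1\times\cdots\times F_n$ on $[0,H]^n$, we write
\[
\Cost(A;F)=\EE_{c\sim F}\Bigl[A_0(c)+\sum_{i\ge1} c_iA_i(c)\Bigr]
\qquad\text{and}\qquad
a_i(z)=\EE_{c_{-i}\sim F_{-i}}A_i(z,c_{-i}),
\]
and call $a_i$ the \emph{interim allocation} of seller $i$. For an interval $B$, we let $F_i|_B$ denote $F_i$ conditioned on $B$. If $F_i(B)=0$, then $F_i|_B$ is a point mass at some point of $B$.

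Running times count arithmetic operations and calls to $A$. We assume throughout that $0<\varepsilon\le nH$.

\subsection{Auctions}

We use the following two standard facts \citep{Myerson,AT}. First, if $y:[0,H]^n\to X$ is such that each $y_i$, for $i\ge1$, is nonincreasing in $c_i$, then the payments
\begin{equation}\label{myerson}
P_i(c)=c_iy_i(c)+\int_{c_i}^H y_i(z,c_{-i})\,dz
\end{equation}
make $y$ dominant-strategy incentive compatible and ex-post individually rational. We call such an auction \emph{truthful}, and call a distribution over such auctions \emph{universally truthful}. (When the agents are buyers, the payments are shifted by a term that does not depend on the agent's own bid.)

Second, call a possibly randomized mechanism $M$ with outcomes in $X$ \emph{Bayesian} if it is Bayesian incentive compatible and interim individually rational for all types in $[0,H]$. Its interim allocations $x_i(\cdot)$ are then nonincreasing, and its expected payment to seller $i$ is at least
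\begin{equation}\label{bic}
\EE_{c_i\sim F_i}\Bigl[c_ix_i(c_i)+\int_{c_i}^Hx_i(z)\,dz\Bigr].
\end{equation}
We write $\Pay(M;F)$ for the expectation of $x_0$ plus the total payment in $M$.

\subsection{Rounding}

\begin{definition}[Envelope Rounding]
A \emph{rounding scheme} specifies, for each seller $i$, a partition of $[0,H]$ into consecutive intervals $B_{i,1},\ldots,B_{i,K_i}$, called \emph{blocks}, and a \emph{representative} $w_{i,b}\ge0$ for each block. Let $\beta_i$ be the index of the block that contains $c_i$, and let $w(c)=(w_{i,\beta_i})_{i}$. The \emph{envelope rounding} of $A$ is the rule $y$ given by $y_0(c)=A_0(w(c))$ and
\[
y_i(c)=\max_{b\ge\beta_i}A_i\bigl(w_{i,b},\,w_{-i}(c_{-i})\bigr)\qquad(i\ge1),
\]
with the payments \eqref{myerson}.
\end{definition}

\begin{lemma}\label{envelope}
Every envelope rounding is a deterministic truthful auction with outcomes in $X$. Its outcome and payments depend only on $(\beta_i)_i$, and can be computed using $\sum_iK_i$ calls to $A$. If $t_{i,b}$ denotes the right endpoint of $B_{i,b}$, then $0\le P_i(c)\le H$ and
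\begin{equation}\label{sums}
y_i(c)\le\sum_{b\ge\beta_i}A_i\bigl(w_{i,b},w_{-i}(c_{-i})\bigr),
\qquad
P_i(c)\le\sum_{b\ge\beta_i}t_{i,b}\,A_i\bigl(w_{i,b},w_{-i}(c_{-i})\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have $y_i(c)\in Q$ and $y_i(c)\ge A_i(w(c))$ for $i\ge1$, so $y(c)\in X$. Raising $c_i$ shrinks the range of the maximum and does not change $w_{-i}$, so $y_i$ is nonincreasing in $c_i$. Fix $c_{-i}$, let $Y_b$ be the value of $y_i$ on $B_{i,b}$, and let $Y_{K_i+1}=0$. Then \eqref{myerson} reads $P_i=\sum_{b\ge\beta_i}t_{i,b}(Y_b-Y_{b+1})$. The remaining claims follow since $0\le Y_b-Y_{b+1}\le A_i(w_{i,b},w_{-i})$.
\end{proof}

Our blocks come from the randomly shifted geometric grid that is used in online bidding \citep[see][]{CKNY}. For $u\in[0,1)$, let $G_u=\{e^{k+u}:k\in\mathbb Z\}$. For $a>0$, let $\up a$ be the least element of $G_u$ that is at least $a$, and let $\sigma_u(a)$ be the sum of all elements of $G_u$ that are at most $\up a$.

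\begin{lemma}[Folklore]\label{bidding}
If $u$ is uniform in $[0,1)$, then $\EE\sigma_u(a)=e\cdot a$ for every $a>0$.
\end{lemma}

\begin{proof}
As $\ln(\up a/a)$ is uniform in $[0,1)$, we have $\EE\up a=(e-1)a$. Summing a geometric series gives $\sigma_u(a)=\frac{e}{e-1}\up a$.
\end{proof}

\section{Rounding Bayesian Allocation Rules}\label{existence}

In this section we derive Lemma~\ref{intro-pointwise}. We work in slightly greater generality, which will let us handle non-monotone algorithms in Section~\ref{empirical}. Fix $A$, $F$ and $\eta\in(0,1]$.

\begin{definition}[Upper Estimate]
A nonincreasing function $h_i:[0,H]\to[\eta,2]$ is an \emph{upper estimate} of $a_i$ if one of the following holds:
\begin{enumerate}
\item[a.] $a_i\le h_i$ everywhere.
\item[b.] $h_i$ takes finitely many values, and for each such value $\lambda$, the set $L=h_i^{-1}(\lambda)$ satisfies $F_i(L)>0$ and $\EE_{z\sim F_i|_L}a_i(z)\le\lambda$.
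\end{enumerate}
\end{definition}

\begin{definition}[Geometric Rounding]
Given upper estimates $h_1,\ldots,h_n$, the \emph{geometric rounding} of $A$ is the following random envelope rounding. Draw $u$ uniformly from $[0,1)$. Let the blocks of seller $i$ be the nonempty level sets of $z\mapsto\up{h_i(z)}$. Draw each $w_{i,b}$ independently from $F_i|_{B_{i,b}}$.
\end{definition}

Since $h_i$ is nonincreasing, the blocks are intervals. Each seller has at most $2+\ln(2/\eta)$ of them.

\begin{lemma}\label{core}
Let $y$ be the geometric rounding of $A$. Then $\EE_y\EE_{c\sim F}y_0(c)=\EE_{c\sim F}A_0(c)$, and for every seller $i$ and every $z\in[0,H]$,
\[
\EE_y\;\EE_{c_{-i}\sim F_{-i}}y_i(z,c_{-i})\;\le\;e\cdot h_i(z).
\]
\end{lemma}

\begin{proof}
Fix $u$. If $c_j\sim F_j$, then $w_{j,\beta_j}$ is obtained by drawing a block according to $F_j$ and then drawing a point from $F_j$ conditioned on that block. It is therefore distributed according to $F_j$, independently across sellers. This proves the claim about $y_0$. It also shows that $w_{-i}(c_{-i})$ is distributed according to $F_{-i}$, independently of the representatives of seller $i$.

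Let $\ell_{i,b}\in G_u$ be the value of $\up{h_i(\cdot)}$ on $B_{i,b}$. Then
\[
\EE A_i\bigl(w_{i,b},w_{-i}(c_{-i})\bigr)=\EE_{w\sim F_i|_{B_{i,b}}}a_i(w)\le\ell_{i,b}.
\]
In case (a) this holds because $a_i\le h_i\le\ell_{i,b}$ on the block. In case (b) it holds because the block is a union of level sets of $h_i$, on each of which $a_i$ averages at most $\ell_{i,b}$.

Let $\beta_i$ be the block of $z$. The numbers $\ell_{i,b}$ for $b\ge\beta_i$ are distinct elements of $G_u$, the largest of which is $\up{h_i(z)}$. By \eqref{sums}, the expectation of $y_i(z,c_{-i})$ given $u$ is at most $\sigma_u(h_i(z))$. Lemma~\ref{bidding} completes the proof.
\end{proof}

\begin{proposition}[Detailed version of Lemma~\ref{intro-pointwise}]\label{pointwise}
If the interim allocations $a_i$ of $A$ are nonincreasing, then for every $\eta\in(0,1]$ there is a distribution over envelope roundings of $A$, each with at most $2+\ln(2/\eta)$ blocks per seller, whose interim allocations are at most $e\cdot(a_i(z)+\eta)$ for all $i$ and $z$.
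\end{proposition}

\begin{proof}
Apply Lemma~\ref{core} with $h_i=a_i+\eta$.
\end{proof}

The social cost and the payments \eqref{bic} are positive linear functionals of the interim allocations. Thus one universally truthful auction approximates both at once, seller by seller.

\begin{remark}\label{coins}
The results of Sections~\ref{existence} to~\ref{payments} also apply to randomized algorithms whose guarantees hold in expectation. One draws the coins of the algorithm once, together with the rounding scheme, and fixes them. The resulting auction is still deterministic.
\end{remark}

\section{Efficiently Rounding Arbitrary Algorithms from Samples}\label{empirical}

In this section we derive Theorem~\ref{intro-cost}. We first note that it suffices to learn an auction that is good in expectation over the samples.

\begin{lemma}\label{select}
Suppose that a polynomial-time procedure outputs a random envelope rounding $y$ with $\EE Z(y)\le V+\varepsilon$, where $V\ge0$ and $Z$ is either $\Cost(\cdot\,;F)$ or $\Pay(\cdot\,;F)$. Then, using $\poly(H,n,1/\varepsilon,\log1/\delta)$ runs of the procedure and additional samples, one can find an envelope rounding $y$ with $Z(y)\le V+4\varepsilon$ with probability at least $1-\delta$.
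\end{lemma}

\begin{proof}
Both objectives are expectations of computable quantities in $[0,2nH]$, so we may assume that $V+2\varepsilon<2nH$. By Markov's inequality, each run has $Z(y)\le V+2\varepsilon$ with probability at least $\varepsilon/(2nH)$. With probability at least $1-\delta/2$, one of $\lceil(2nH/\varepsilon)\ln(2/\delta)\rceil$ independent runs does so. By Hoeffding's inequality, polynomially many fresh samples estimate $Z$ for all runs to within $\varepsilon$, with probability at least $1-\delta/2$. Output the run with the lowest estimate.
\end{proof}

To obtain an upper estimate for a non-monotone algorithm we use ironing \citep{Myerson,HL}, in the following discrete form.

\begin{lemma}\label{iron}
Given positive numbers $p_1,\ldots,p_r$ and real numbers $\hat a_1,\ldots,\hat a_r$, one can compute in polynomial time numbers $h_1\ge\cdots\ge h_r$ such that:
\begin{enumerate}
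\item[a.] On each maximal run of indices on which $h$ is constant, it equals the $p$-weighted average of $\hat a$.
\item[b.] $\sum_kp_k\varphi_kh_k\le\sum_kp_k\varphi_k\hat a_k$ for every nondecreasing sequence $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q_k=\sum_{l\le k}p_l$. Let $\Gamma$ be the piecewise linear function with $\Gamma(0)=0$ and slope $\hat a_k$ on $[q_{k-1},q_k]$, and let $\bar\Gamma$ be its least concave majorant. Let $h_k$ be the slope of $\bar\Gamma$ on $[q_{k-1},q_k]$. The two functions agree at the ends of each linear piece of $\bar\Gamma$, which gives (a). Summation by parts gives
\[
\sum_kp_k\varphi_k(h_k-\hat a_k)=-\sum_{k<r}(\varphi_{k+1}-\varphi_k)\bigl(\bar\Gamma(q_k)-\Gamma(q_k)\bigr)\le0.\qedhere
\]
\end{proof}

We will use two elementary facts about total variation distance. The distance between two product distributions is at most the sum of the distances between their factors. The expected distance between a distribution on $m$ points and the empirical distribution of $t$ samples from it is at most $\frac12\sqrt{m/t}$.

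\begin{theorem}[Detailed version of Theorem~\ref{intro-cost}]\label{cost}
There is a randomized learner, using $\poly(H,n,1/\varepsilon,\log1/\delta)$ time and samples, such that the following holds. For every covering environment $X$, every algorithm $A$ for $X$, and every product distribution $F$ on $[0,H]^n$, the learner outputs an envelope rounding $y$ of $A$ that, with probability at least $1-\delta$, satisfies
\[
\Cost(y;F)\le e\cdot\Cost(A;F)+\varepsilon.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{select}, applied with $\varepsilon/4$, it suffices to achieve this bound in expectation. Let
\[
m=\Bigl\lceil\frac{10nH}{\varepsilon}\Bigr\rceil,\qquad
\eta=\frac{\varepsilon}{25nH},\qquad
t=\Bigl\lceil m\Bigl(\frac{3n^2H}{\varepsilon}\Bigr)^2\Bigr\rceil.
\]
Divide $[0,H]$ into $m$ intervals of equal length, called \emph{cells}. Let $\varphi(z)$ be the right endpoint of the cell that contains $z$. The procedure is as follows:
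\begin{enumerate}
\item Draw $t$ samples from each $F_i$. Let $\hat F_i$ be their empirical distribution, and let $\hat F=\hat F_1\times\cdots\times\hat F_n$.
\item For each $i$, partition $[0,H]$ into intervals, called \emph{segments}, each of which is a union of cells exactly one of which has positive $\hat F_i$-mass.
\item For each $i$ and each segment $J$, estimate $a_{i,J}=\EE_{c\sim\hat F}[A_i(c)\mid c_i\in J]$ by averaging over random profiles. Let $\hat a_{i,J}$ be the estimate plus $\eta$. Use enough profiles that, with probability at least $1-\eta$, we have $a_{i,J}\le\hat a_{i,J}\le a_{i,J}+2\eta$ for all $i$ and $J$. (By Hoeffding's inequality, polynomially many suffice.)
\item For each $i$, apply Lemma~\ref{iron} to $(\hat a_{i,J})_J$ with the weights $\hat F_i(J)$. View the result as a function $h_i$ on $[0,H]$ that is constant on segments.
\item Output the geometric rounding $y$ of $A$ with respect to $\hat F$ and $h_1,\ldots,h_n$.
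\end{enumerate}

Let $f(c)=y_0(c)+\sum_i\varphi(c_i)y_i(c)\in[0,2nH]$. Fix the samples, and suppose that Step~3 succeeds. By Lemma~\ref{iron}(a), each $h_i$ takes values in $[\eta,1+\eta]$ and is an upper estimate, of type (b), of the interim allocation of $A$ under $\hat F$. On the part of a segment $J$ that lies in the support of $\hat F_i$, the function $\varphi$ has a single value $\varphi_{i,J}$, and these values increase with $J$. By Lemma~\ref{core} and then Lemma~\ref{iron}(b),
\begin{align*}
\EE_y\EE_{c\sim\hat F}f(c)
&\le\EE_{c\sim\hat F}A_0(c)+e\sum_{i,J}\hat F_i(J)\,\varphi_{i,J}\,h_i(J)\\
&\le\EE_{c\sim\hat F}A_0(c)+e\sum_{i,J}\hat F_i(J)\,\varphi_{i,J}\,(a_{i,J}+2\eta)\\
&\le e\cdot\Cost(A;\hat F)+enH\bigl(1/m+2\eta\bigr).
\end{align*}
A failure of Step~3 adds at most $2nH\eta$ to the expectation.

It remains to pass from $\hat F$ to $F$. Every block is a union of cells, so $f$ depends only on the cells that contain $c_1,\ldots,c_n$. Let $\Delta$ be the total variation distance between the distributions of this tuple of cells under $F$ and under $\hat F$. Then $\EE\Delta\le\frac n2\sqrt{m/t}$, and
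\[
\Cost(y;F)\le\EE_{c\sim F}f(c)\le\EE_{c\sim\hat F}f(c)+2nH\Delta.
\]
Averaged over the samples, a draw from $\hat F$ is a draw from $F$. Hence $\EE\Cost(A;\hat F)=\Cost(A;F)$, and
\[
\EE\Cost(y;F)\le e\cdot\Cost(A;F)+nH\Bigl(\frac em+(2e+2)\eta+n\sqrt{m/t}\Bigr).
\]
The last term is at most $\bigl(\frac{e}{10}+\frac{2e+2}{25}+\frac13\bigr)\varepsilon<\varepsilon$.
\end{proof}

Note that the proof needs no uniform convergence over a class of auctions. The output is constant on products of cells, and the distribution of the cells is learned in total variation. This is why no bound on the number of roundings of $A$ is required.

\section{Minimizing Payments}\label{payments}

In this section we derive Theorem~\ref{intro-payment}. The geometric grid is now placed on prices rather than on interim allocations. By \eqref{sums}, if the algorithm selects a seller at block $b$, then the envelope may pay the price $t_b$ to every type in that block or a lower one. We choose the representative of block $b$ so as to charge the algorithm exactly this expected amount. The next lemma shows that such charges are not much larger than the payments of any Bayesian mechanism.

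Fix $\eta\in(0,1)$ and $u\in[0,1)$. Let $t_1<\cdots<t_{K-1}$ be the elements of $G_u\cap[\eta H,H)$, and let $t_K=H$. Thus $K\le\lceil\ln(1/\eta)\rceil+1$. All sellers have the same blocks, $B_1=[0,t_1]$ and $B_b=(t_{b-1},t_b]$ for $b\ge2$. Let $p_{i,b}=F_i(B_b)$ and $q_{i,b}=\sum_{b'\le b}p_{i,b'}$, with $q_{i,0}=0$.

\begin{lemma}\label{prices}
Let $x_i:[0,H]\to[0,1]$ be nonincreasing, let $\pi_i$ be the quantity \eqref{bic}, and let $\bar x_{i,b}=\EE_{z\sim F_i|_{B_b}}x_i(z)$. If $u$ is uniform in $[0,1)$, then
\[
\EE_u\sum_bt_b\,q_{i,b}\,\bar x_{i,b}\le e\cdot(\pi_i+\eta H).
\]
\end{lemma}

\begin{proof}
We have $x_i=\int_0^1\mathbf 1_{\{x_i>s\}}\,ds$, and both $\pi_i$ and $\bar x_{i,b}$ are linear in $x_i$. It therefore suffices to consider $x_i=\mathbf 1_D$, where $D$ is $[0,\tau)$ or $[0,\tau]$. In this case $\pi_i=\tau F_i(D)$.

Let $B_{b^*}$ be the block that contains $\tau$. For $b>b^*$ we have $\bar x_{i,b}=0$. For $b\le b^*$, all blocks before $B_b$ lie in $D$, so
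\[
q_{i,b}\,\bar x_{i,b}\le q_{i,b-1}+p_{i,b}\,\bar x_{i,b}=q_{i,b-1}+F_i(D\cap B_b)\le F_i(D).
\]
Let $\tau'=\max\{\tau,\eta H\}$. Then $t_{b^*}\le\up{\tau'}$, and $t_1,\ldots,t_{b^*-1}$ are distinct elements of $G_u$ that are smaller than $\tau$. Hence $\sum_{b\le b^*}t_b\le\sigma_u(\tau')$. By Lemma~\ref{bidding}, the expectation in the statement is at most $e\tau'F_i(D)\le e(\pi_i+\eta H)$.
\end{proof}

\begin{theorem}[Detailed version of Theorem~\ref{intro-payment}]\label{payment}
There is a randomized learner, using $\poly(H,n,\alpha,1/\varepsilon,\log1/\delta)$ time and samples, such that the following holds. For every covering environment $X$, every $\alpha$-approximation algorithm $A$ for $X$, and every product distribution $F$ on $[0,H]^n$, the learner outputs an envelope rounding $y$ of $A$ that, with probability at least $1-\delta$, satisfies
\[
\Pay(y;F)\le e\alpha\cdot\inf_{M\ \mathrm{Bayesian}}\Pay(M;F)+\varepsilon.
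\]
\end{theorem}

\begin{proof}
By Lemma~\ref{select}, it again suffices to achieve the bound in expectation. Let $\eta=\varepsilon/(6\alpha nH)$, and let $s$ be a number of samples to be chosen below. The procedure is as follows:
\begin{enumerate}
\item Draw $u$ uniformly from $[0,1)$, and form the blocks $B_1,\ldots,B_K$.
\item Draw $s$ samples from each $F_i$, of which $N_{i,b}$ fall in $B_b$. Let $\hat p_{i,b}=(N_{i,b}+1)/(s+K)$ and $\hat q_{i,b}=\sum_{b'\le b}\hat p_{i,b'}$.
\item Output the envelope rounding $y$ of $A$ with representatives $w_{i,b}=t_b\,\hat q_{i,b}/\hat p_{i,b}$.
\end{enumerate}

Let $\Delta$ be the sum over $i$ of the total variation distances between $p_i$ and $\hat p_i$. Given $u$, we have $\EE\Delta\le n\bigl(\frac12\sqrt{K/s}+K/s\bigr)$. Fix $u$ and the samples. Let $\hat\EE$ denote expectation when the block indices $\beta_i$ are drawn independently from $\hat p_i$, and write $w=(w_{i,\beta_i})_i$.

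\emph{The payments are bounded by the objective of $A$.} By \eqref{sums} and independence,
\[
\hat\EE P_i\le\sum_bt_b\,\hat q_{i,b}\,\hat\EE A_i(w_{i,b},w_{-i})
=\sum_b\hat p_{i,b}\,w_{i,b}\,\hat\EE A_i(w_{i,b},w_{-i})
=\hat\EE\bigl[w_iA_i(w)\bigr].
\]
The quantity $y_0+\sum_iP_i$ lies in $[0,2nH]$ and depends only on the block indices. Therefore,
\begin{equation}\label{upper}
\Pay(y;F)\le\alpha\cdot\hat\EE\inf_{x\in X}\Bigl(x_0+\sum_iw_ix_i\Bigr)+2nH\Delta.
\end{equation}

\emph{The optimum of this objective is bounded by the payments of $M$.} Let $M$ be a Bayesian mechanism with interim allocations $x_i(\cdot)$, and let $\mu_0$ be its expected value of $x_0$ under $F$. Given the block indices, draw $c_i\sim F_i|_{B_{\beta_i}}$ independently and run $M$ on $c$. This yields an outcome in $X$. The distribution of $c$ is within $\Delta$ of $F$ in total variation, and that of $c_{-i}$ is within $\Delta$ of $F_{-i}$. So the expected value of $x_0$ is at most $\mu_0+nH\Delta$, and the expected allocation of seller $i$ given $\beta_i=b$ is at most $\bar x_{i,b}+\Delta$. Using also $\hat q_{i,b}\le q_{i,b}+\Delta$, we obtain
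\begin{align*}
\hat\EE\inf_{x\in X}\Bigl(x_0+\sum_iw_ix_i\Bigr)
&\le\mu_0+nH\Delta+\sum_{i,b}t_b\,\hat q_{i,b}\,(\bar x_{i,b}+\Delta)\\
&\le\mu_0+\sum_{i,b}t_b\,q_{i,b}\,\bar x_{i,b}+(2K+1)nH\Delta.
\end{align*}

Substitute this into \eqref{upper} and take expectations. By Lemma~\ref{prices} and \eqref{bic},
\[
\EE\Pay(y;F)\le e\alpha\cdot\Pay(M;F)+e\alpha n\eta H+\alpha nH\cdot\EE\bigl[(2K+3)\Delta\bigr].
\]
The second term is less than $\varepsilon/2$. A polynomial choice of $s$, which does not depend on $M$, makes the third term at most $\varepsilon/2$.
\end{proof}

\section{Beyond Priors}\label{noprior}

In this section we derive Theorem~\ref{intro-priorfree}. Costs are now arbitrary positive numbers, and $X$ is binary, so we identify outcomes with sets of sellers. We assume that no seller is \emph{indispensable}, that is, contained in every feasible set. (No finite payment could ensure the participation of such a seller.)

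In the previous sections, the prior ensured that every bid inspected by the envelope also arises with some probability in an actual run of the algorithm. We now ensure this by inflating each bid at random. Random perturbation of bids was used for a different purpose, the computation of payments, by \citet{BKS}.

\begin{theorem}[Detailed version of Theorem~\ref{intro-priorfree}]\label{priorfree}
Let $A$ be a deterministic $\alpha$-approximation algorithm for $X$, and let $D=\max\{2,\lceil\log_2(n\alpha)\rceil\}$. There is a universally truthful auction that, on every cost profile, has expected social cost at most $4\alpha(D+1)$ times the optimum. Its running time is polynomial in $n$, $\log\alpha$ and the bit length of the bids.
\end{theorem}

\begin{proof}
The auction is as follows:
\begin{enumerate}
\item Draw $d_1,\ldots,d_n$ independently. Each equals $d$ with probability $2^{-d}/D$ for $d=1,\ldots,D$, and equals $0$ otherwise.
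\item Let $k_i=\lceil\log_2c_i\rceil$ and $w_i=2^{k_i+d_i}$.
\item Buy from seller $i$ if $i\in A(2^k,w_{-i})$ for some integer $k\ge k_i$. In that case pay her $2^k$ for the largest such $k$.
\end{enumerate}

The set of all sellers other than $i$ is feasible, so $A$ does not select $i$ when $2^k>\alpha\sum_{j\ne i}w_j$. Step~3 therefore inspects only polynomially many values of $k$. For fixed $d_1,\ldots,d_n$, the vector $w_{-i}$ does not depend on $c_i$. Hence seller $i$ faces a take-it-or-leave-it price that does not depend on her bid, and the auction is truthful. The purchased set contains $S=A(w)$, so it is feasible.

Write $w(S)=\sum_{i\in S}w_i$. Call a purchased seller $i$ \emph{near} if $i\in A(2^{k_i+d},w_{-i})$ for some $d\in\{0,\ldots,D\}$, and \emph{far} otherwise. Every seller in $S$ is near.

Let $\xi_{i,d}$ be the probability, over $w_{-i}$, that $i\in A(2^{k_i+d},w_{-i})$. Since $D\ge2$, we have $\Pr[d_i=d]\ge2^{-d}/D$ for $d=0$ as well. By independence,
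\[
\EE w(S)=\sum_i\sum_{d=0}^D\Pr[d_i=d]\,2^{k_i+d}\,\xi_{i,d}\ge\frac1D\sum_ic_i\sum_{d=0}^D\xi_{i,d}.
\]
So the expected total cost of the near sellers is at most $D\cdot\EE w(S)$.

If $i$ is far, then $i\notin S$, and $i\in A(2^k,w_{-i})$ for some $k>k_i+D$. On that input $S$ is feasible and still has weight $w(S)$, so $2^k\le\alpha w(S)$. Hence $c_i\le2^{-D}\alpha w(S)\le w(S)/n$. So the total cost of the far sellers is at most $w(S)$.

Finally, $\EE2^{d_i}\le2$, so $\EE w_i\le4c_i$. If $S^*$ is an optimal set for $c$, then $\EE w(S)\le\alpha\EE w(S^*)\le4\alpha\sum_{i\in S^*}c_i$. The theorem follows.
\end{proof}

\appendix

\section{An Example on the Constant $e$}\label{examples}

Call a reduction a \emph{resampling reduction} if it works as follows. It draws independent random maps $s_1,\ldots,s_n$ from types to types, such that $s_i(c_i)\sim F_i$ when $c_i\sim F_i$, where the probability is over both $s_i$ and $c_i$. It then outputs a deterministic truthful auction $y$ with $y_i(c)\ge A_i(s_1(c_1),\ldots,s_n(c_n))$ for all $i$ and $c$. Geometric rounding, for a fixed shift $u$, is of this form. We show that no such reduction beats $e$, even with full knowledge of $A$ and $F$. This is a limitation of the method, and not a lower bound for all reductions.

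For a set $\mathcal B\subseteq\{1,\ldots,K\}$ that contains $K$, and for $T\in\{1,\ldots,K\}$, let $\kappa(\mathcal B,T)$ be the sum of the elements of $\mathcal B$ up to and including the first one that is at least $T$. \citet{CKNY} prove that for every $\gamma>0$ there is a $K$ for which no random $\mathcal B$ satisfies $\EE\kappa(\mathcal B,T)\le(e-\gamma)T$ for all $T$.

\begin{proposition}
For every $\gamma>0$ there are a two-seller binary environment, a product distribution $F$, and an algorithm $A$ with nonincreasing interim allocations, such that every resampling reduction has $\EE\Cost(y;F)\ge(e-\gamma)\cdot\Cost(A;F)$.
\end{proposition}

\begin{proof}
By the result just quoted and the minimax theorem, there are a $K$ and a probability vector $(\mu_T)_{T\le K}$ such that $\sum_T\mu_T\kappa(\mathcal B,T)/T\ge e-\gamma/2$ for every $\mathcal B$. By a small perturbation, we may take all $\mu_T$ to be positive.

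Write $T_j=K+1-j$, and let $\rho\le1/2$ be small. Seller~1 has types $j=1,\ldots,K$, with probabilities $p_j\propto\rho^j$ and costs $z_j=\mu_{T_j}/(T_jp_j)$. These costs increase with $j$ when $\rho$ is small enough. Seller~2 has a cost that is uniform in $[0,1]$. Let $H=\max\{z_K,1\}$ and $X=\{0,1\}^2$. Choose disjoint intervals $I_j\subseteq[0,1]$ of lengths $T_j/K^2$.

The algorithm $A$ never selects seller~2. It selects seller~1 of type $j$ exactly when $c_2\in I_j$. (Other bids of seller~1 are treated as the next higher type, or as type $K$ if there is none.) Then $\Cost(A;F)=\sum_jp_jz_jT_j/K^2=1/K^2$.

Since $s_1$ preserves $F_1$, we have $\Pr[s_1(j)>j]\le\sum_{k>j}p_k/p_j\le2\rho$. So with probability at least $1-2K\rho$ we have $s_1(j)\le j$ for all $j$. Fix such an $s_1$. Let $\mathcal B$ be the set of running maxima of the sequence $T_{s_1(K)},T_{s_1(K-1)},\ldots,T_{s_1(1)}$, whose last term is $K$.

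By monotonicity, $y$ buys from type $j$ whenever $s_2(c_2)\in I_{s_1(j')}$ for some $j'\ge j$. The intervals are disjoint and $s_2(c_2)$ is uniform. So this event has probability $1/K^2$ times the sum of the distinct values $T_{s_1(j')}$ with $j'\ge j$. Since $T_{s_1(j)}\ge T_j$, this sum is at least $\kappa(\mathcal B,T_j)$. Therefore,
\[
\EE\Cost(y;F)\ge(1-2K\rho)\cdot\frac{e-\gamma/2}{K^2},
\]
which is at least $(e-\gamma)\cdot\Cost(A;F)$ for small enough $\rho$.
\end{proof}

\end{document}
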